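\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theoremstar}{Theorem}
\renewcommand{\thetheoremstar}{\Alph{theoremstar}}
\newtheorem{corstar}[theoremstar]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Sd}{\mathrm{Sd}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\III}{\mathrm{III}}

\title[Nonsingular Bernoulli actions of free groups]{Nonsingular Bernoulli actions of free groups:\\ a complete type III invariant}
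\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the strongly ergodic type III Bernoulli actions of the free groups $\F_n$, $n\geq 3$, introduced by Vaes and Wahl, up to orbit equivalence and up to isomorphism of their crossed products. No almost periodicity is assumed. The complete invariant is an explicit $[0,\infty]$-valued measure on $\R$, taken up to a scalar, which is computed from the law of the log-likelihood ratio of the two marginals. When this law is atomic, the classification reduces to the Sd invariant. When it is absolutely continuous, all the actions are orbit equivalent. When it is a Cantor measure, the crossed product factor remembers both the rank $n$ and the symmetrized law itself.
\end{abstract}

\subjclass[2020]{37A20, 37A40, 46L10, 46L36}
\keywords{Bernoulli actions; Free groups; Orbit equivalence; Strong ergodicity; Type III factors}

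\maketitle

\section{Introduction and statement of the main results}

Amenable ergodic equivalence relations of type III are classified by their associated flow \cite{Kr76,CFW81}. For strongly ergodic relations, Houdayer, Marrakchi and Verraedt \cite{HMV17} introduced the invariants $\Sd$ and $\tau$, modelled on those of Connes for full factors \cite{Co74}. They asked for actions of free groups with prescribed invariants. Vaes and Wahl \cite[Section 7]{VW17} answered this question with a family of nonsingular Bernoulli actions. The purpose of this paper is to decide exactly when two of these actions are orbit equivalent.

In the probability measure preserving (pmp) case, the rank of the free group is a complete invariant of Bernoulli actions, by the theorems of Gaboriau \cite{Ga00} and Bowen \cite{Bo11}. In type III, the closest earlier work is that of Vaes and Verjans \cite{VV22}, who treat free products of $\Z$ with arbitrary nonamenable groups. They prove that $\tau$ is not complete: the crossed product also remembers the measure class generated under convolution by the law of the log-likelihood ratio. They also obtain isomorphism theorems in special cases. We will see that their measure class is not complete either.

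We work with a slightly larger family than that of \cite{VW17}. Let $n\geq 2$ and let $a_1,\dots,a_n$ be free generators of $\F_n$. For $2\leq i\leq n$, let $\nu_i\sim\eta_i$ be equivalent probability measures on a standard Borel space $Y_i$. We always assume that $\nu_i\neq\eta_i$ for at least one $i$. Put
\begin{equation}\label{eq:bernoulli}
(X,\mu)=\prod_{g\in\F_n}\prod_{i=2}^n (Y_i,\mu_{i,g}),\qquad
\mu_{i,g}=\begin{cases}\nu_i&\text{if the last letter of $g$ is $a_i$,}\\ \eta_i&\text{otherwise.}\end{cases}
\end{equation}
The shift $(gx)_{i,k}=x_{i,g^{-1}k}$ is a free ergodic nonsingular action of type III. The \emph{Vaes--Wahl actions} are those for which $Y_i$ is a point for $i<n$. They are strongly ergodic when $n\geq3$. We call
\begin{equation}\label{eq:m}
m=\sum_{i=2}^n\Big[\Big(\log\frac{\rd\eta_i}{\rd\nu_i}\Big)_*\nu_i+\Big(\log\frac{\rd\nu_i}{\rd\eta_i}\Big)_*\eta_i\Big]
\end{equation}
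the \emph{weight measure} of the action \eqref{eq:bernoulli}.

The invariant is obtained by giving infinite mass to a certain part of the real line. Let $\sigma$ be a probability measure equivalent to the restriction of $\sum_{k\geq1}m^{*k}$ to $\R\setminus\{0\}$. Let $\rho_m$ be the largest part of $m\otimes\sigma$ whose image under $(w,u)\mapsto(w+u,u)$ is absolutely continuous with respect to $(m*\sigma)\otimes\sigma$. Let $m^\flat$ be the sum of the images of $\rho_m$ under $(w,u)\mapsto w$ and $(w,u)\mapsto w+u$. The \emph{saturation} of $m$ is the measure $\overline m$ given by
\[
\overline m(B)=\begin{cases}m(B)&\text{if } m^\flat(B)=0,\\ \infty&\text{if } m^\flat(B)>0.\end{cases}
\]
It does not depend on the choice of $\sigma$.

\begin{theoremstar}\label{thm:main}
Let $\F_n\curvearrowright X$ and $\F_{n'}\curvearrowright X'$ be two actions of the form \eqref{eq:bernoulli}, with weight measures $m$ and $m'$. Assume that $m$ or $m'$ has an atom. Then the following assertions are equivalent:
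\begin{itemize}
\item[(i)] The two actions are orbit equivalent.
\item[(ii)] The factors $\rL^\infty(X)\rtimes\F_n$ and $\rL^\infty(X')\rtimes\F_{n'}$ are isomorphic.
\item[(iii)] There is $t>0$ such that $\overline{m'}=t\,\overline m$.
\end{itemize}
The implications $\mathrm{(iii)}\Rightarrow\mathrm{(i)}\Rightarrow\mathrm{(ii)}$ hold without the assumption on atoms.
\end{theoremstar}

The weight measure of a Vaes--Wahl action has mass at least $2(n-2)$ at $0$. So Theorem \ref{thm:main} classifies all Vaes--Wahl actions with $n\geq3$.

Our first consequence is that the Sd invariant of \cite{HMV17} is complete in the almost periodic case. This is a counterpart for equivalence relations of Shlyakhtenko's classification of almost periodic free Araki--Woods factors \cite{Sh97}.

\begin{corstar}\label{cor:ap}
Consider the actions \eqref{eq:bernoulli}, for all $n\geq2$, such that every $\rd\eta_i/\rd\nu_i$ is a step function. They are strongly ergodic, and two of them are orbit equivalent if and only if they have the same $\Sd$ invariant. In particular, for each $\lambda\in(0,1)$, those of type $\III_\lambda$ are all orbit equivalent.
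\end{corstar}

Continuous laws can behave in two opposite ways. Call a nonatomic measure $\theta$ on $\R$ \emph{thin} if it is singular to all but countably many of its translates. The middle third Cantor measure is thin.

\begin{corstar}\label{cor:cont}
Consider the Vaes--Wahl actions with $n\geq3$ such that $\log(\rd\eta_n/\rd\nu_n)$ has a nonatomic law. Write $m=2(n-2)\delta_0+m_c$.
\begin{itemize}
\item[(i)] Those for which $m_c$ is absolutely continuous are all orbit equivalent.
\item[(ii)] Two actions for which $m_c$ and $m_c'$ are thin have isomorphic crossed products if and only if $n=n'$ and $m_c=m'_c$.
\end{itemize}
\end{corstar}

Item (ii) is an equality of measures, not only of measure classes. Also, for a fixed pair of marginals, neither $\tau$ nor the measure class of \cite{VV22} depends on $n\geq3$, while the factors in (ii) are pairwise nonisomorphic. For comparison, the classification of non almost periodic free Araki--Woods factors in \cite{HSV16} requires that the continuous part of the spectral measure dominate its convolution square. Theorem \ref{thm:main} needs no such condition.

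The proof has three steps. We first replace the Bernoulli action by a random tree $\cR(m)$ whose weighted edges form a Poisson process. In this model, the ends of the edges can be moved without losing independence, and we use this to prove that $\cR(m)\cong\cR(\overline m)$. Next, we show that every orbit equivalence can be made to scale the measures on a corner. Finally, we compare two independent families of edges on the same equivalence relation. An edge of one family either corresponds to a single edge of the other or has its weight in the saturated part.

Several ingredients have precedents. Edge sliding is a standard tool in the theory of cost \cite{Ga00}, and it is used in type III in \cite{Po24,GPTTW26}. Applying Dye's theorem inside a free factor comes from \cite{Bo11}. Lemma \ref{lem:calculus}(iii) is a form of Thorisson's coupling theorem \cite{Th96}. Singling out a state by the nonamenability of its centralizer is the strategy of \cite{HSV16,VV22}, and our proof of this step adapts Ozawa's treatment of Bernoulli actions \cite{Oz06}.

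Our proof of necessity requires an atom, so the following question remains open.

\begin{problem}
Does $\mathrm{(i)}\Rightarrow\mathrm{(iii)}$ hold in Theorem \ref{thm:main} when both $m$ and $m'$ are nonatomic?
\end{problem}

\tableofcontents

\section{Preliminaries}

\subsection{Notations}
Equivalence relations are nonsingular and have countable classes. For a relation $\cR$ on $(X,\mu)$, we normalize the modulus by
\[
\mu(\varphi(A))=\int_A\delta_\mu(\varphi x,x)\,\rd\mu(x),\qquad \varphi\in[\cR],
\]
and we call $\cR_\mu=\ker\delta_\mu$ the \emph{kernel}. When two relations come with probability measures, $\cR\cong\cR'$ means that there is a \emph{measure preserving} isomorphism. A restriction $\cR|_U$ carries the normalized restricted measure.

A measure is \emph{s-finite} if it is a countable sum of finite measures. We write $\infty\cdot\theta=\theta+\theta+\cdots$, so that $\overline m=m+\infty\cdot m^\flat$. For a measure $\alpha$ on $\R$, define $\alpha^*$ by
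\[
\int f\,\rd\alpha^*=\int f(-w)e^w\,\rd\alpha(w).
\]
We say that $\alpha$ is \emph{balanced} if $\alpha^*=\alpha$. The measure \eqref{eq:m} is balanced. The class of a balanced measure is invariant under $w\mapsto-w$.

\subsection{Known results}
We use the following facts.
\begin{itemize}
\item \emph{Dye's theorem} \cite{Dy59}. Two ergodic hyperfinite measure preserving relations on nonatomic spaces of the same finite mass are isomorphic. The isomorphism can be chosen to match two given finite partitions with the same masses.
\item \emph{Cost} \cite{Ga00}. A pmp relation generated by an acyclic graph has cost equal to half the expected degree. If the cost exceeds $1$, the relation is nonamenable.
\item \emph{Reiter's condition} \cite{CFW81,Ka97}. A relation $\cS$ is amenable if there are measurable families of probability measures $q_N(x)$ on $[x]_\cS$ with $\|q_N(x)-q_N(y)\|_1\to0$ for a.e.\ $(x,y)\in\cS$. Amenability passes to subrelations.
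\item \emph{Mecke's formula} \cite[Theorem 4.1]{LP17}. Seen from one of its points, the remaining points of a Poisson process form a Poisson process with the same intensity.
\item \emph{Unique Cartan subalgebra} \cite{HV13}. For a free ergodic nonamenable nonsingular action $\F_n\curvearrowright X$, the algebra $\rL^\infty(X)$ is the only Cartan subalgebra of the crossed product, up to unitary conjugacy.
\end{itemize}

\subsection{Bernoulli actions as labelled trees}\label{sec:labels}
View $x_{i,k}$ as the label of the oriented edge $ka_i^{-1}\to k$ of the Cayley tree of $\F_n$. Its law is $\nu_i$ if this edge points away from the identity, and $\eta_i$ otherwise. The $a_1$-edges have no label. Replacing $x$ by $g^{-1}x$ moves the root of the tree to $g$, and changes the status only of the edges on the geodesic from the identity to $g$. Therefore
\begin{equation}\label{eq:RN}
\log\delta_\mu(g^{-1}x,x)=\sum\pm\log\frac{\rd\eta_i}{\rd\nu_i}(x_{i,k}),
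\end{equation}
where the sum is over the labelled edges of this geodesic. The sign is $+$ when the edge is crossed along its orientation.

The generator $a_1$ acts as a pmp Bernoulli shift, so the kernel of the orbit relation is ergodic. The density of an equivalent invariant measure would then be constant. Since $\delta_\mu\neq1$, the relation is of type III. In particular, it is isomorphic, as a nonsingular relation, to each of its non-null restrictions.

\subsection{Saturation}
The definition of $\overline m$ makes sense for every finite balanced measure $m$ not concentrated at $0$. The saturation is balanced and $\overline{tm}=t\,\overline m$. Let $\Lambda(m)$ be the subgroup of $\R$ generated by the atoms of $m$. Every atom of $\overline m$ lies in $\Lambda(m)$.

\begin{lemma}\label{lem:sat}
Let $m$ be as above and put $\Lambda=\Lambda(m)$.
\begin{itemize}
\item[(i)] Let $\rho\ll m\otimes\sigma$ be a finite measure whose image under $(w,u)\mapsto(w+u,u)$ is absolutely continuous with respect to some product measure. Then $\rho\ll\rho_m$.
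\item[(ii)] If $\Lambda\neq0$, then $m*\delta_\lambda\ll m^\flat$ and $\overline m(\{\lambda\})=\infty$ for all $\lambda\in\Lambda$.
\item[(iii)] If $\Lambda=0$, then $\overline m(\{0\})=m(\{0\})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A finite measure that has a density with respect to a product measure also has one with respect to the product of its own marginals. Here the marginals are absolutely continuous with respect to $m*\sigma$ and $\sigma$.

(ii) Every $\lambda\in\Lambda\setminus\{0\}$ is an atom of $\sigma$, and $m\otimes\delta_\lambda\ll\rho_m$ by (i). Thus $m^\flat$ dominates both $m$ and $m*\delta_\lambda$.

(iii) Now $\sigma$ is nonatomic, hence so is $m*\sigma$. The image of $\delta_0\otimes\sigma$ lives on the diagonal, which is null for $(m*\sigma)\otimes\sigma$. So $m^\flat(\{0\})=0$.
\end{proof}

\section{Poisson equivalence relations}

In the first two subsections, $\cQ$ is any equivalence relation on a standard probability space $(X,\mu)$.

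\subsection{The construction}
An \emph{edge system} over $\cQ$ is a standard $\sigma$-finite measure space $(T,\fm)$ with Borel maps $s,r:T\to X$ and $w:T\to\R$. We require that $s_*\fm$ and $r_*\fm$ be absolutely continuous with respect to $\mu$, and that $(s,r,w)$ be injective on no set of positive measure. The \emph{profile} of the system is the s-finite measure $M=(s,r,w)_*\fm$.

Write $M=fM_0$ with $M_0$ finite and $0\leq f\leq\infty$. The conditional measures of $\fm$ are nonatomic. So $T$ is isomorphic, over $X\times X\times\R$, to
\[
\{(z,t): 0\leq t<f(z)\}\quad\text{with the measure } M_0\otimes\Leb .
\]
Hence the profile determines the system, and every s-finite measure with absolutely continuous $X$-marginals is a profile. Sums of profiles correspond to disjoint unions of systems.

Disintegrate
\[
\fm=\int_X\fm_x^+\,\rd\mu(x)\quad\text{along } s,\qquad e^w\fm=\int_X\fm_x^-\,\rd\mu(x)\quad\text{along } r.
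\]
Given $x\in X$, we build a random rooted network. Start with a copy of the class $[x]_\cQ$, rooted at $x$. Copies of classes are called \emph{blocks} and their points are called \emph{vertices}. At each vertex $v$ of the first block, take independent Poisson processes with intensities $\fm_v^+$ and $\fm_v^-$.
\begin{itemize}
\item For each point $e$ of the first process, add a new copy of $[r(e)]_\cQ$, and an edge labelled $e$ from $v$ to its vertex $r(e)$.
\item For each point $e$ of the second process, add a new copy of $[s(e)]_\cQ$, and an edge labelled $e$ from its vertex $s(e)$ to $v$.
\end{itemize}
Repeat this in every new block with fresh Poisson processes. The blocks and edges form a tree. Let $\bP_x$ be the law of the rooted network, and put $\bP=\int\bP_x\,\rd\mu(x)$.

The labels of the edges are almost surely distinct. They provide a measurable enumeration of the vertices and rule out automorphisms. So the rooted networks form a standard probability space. We denote by $\cQ[M]$ the equivalence relation given by change of root. Its classes are the vertex sets of the networks.

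A \emph{step} is an edge together with a direction of travel. Its \emph{increment} is $w(e)$ along the orientation and $-w(e)$ against it.

\begin{lemma}\label{lem:modulus}
The relation $\cQ[M]$ is nonsingular. Within a block, $\delta_\bP$ agrees with $\delta_\mu$. For a step from $v$ to $v'$, the number $\log\delta_\bP(v',v)$ is its increment.
\end{lemma}

\begin{proof}
Given the root block, the rest of the network does not depend on where the root sits in that block. This proves the assertion within blocks.

Consider the measure on networks with a distinguished edge leaving the root, obtained by integrating the counting measure against $\bP$. By Mecke's formula, the label $e$ has distribution $\fm$, and the two sides of the edge are independent with laws $\bP_{s(e)}$ and $\bP_{r(e)}$. For a distinguished edge entering the root, the description is the same with $e^w\fm$ in place of $\fm$. So moving the root along the edge has Radon--Nikodym derivative $e^{w(e)}$.
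\end{proof}

For a measure $\alpha$ on $\R$, we abbreviate $[\alpha]=\mu\otimes\mu\otimes\alpha$ and write $\cQ[\alpha]$ for the associated relation. Here every edge leads to an independent $\mu$-distributed point. We have
\begin{equation}\label{eq:moves}
\cQ[\alpha+\beta]\cong\cQ[\alpha^*+\beta]\qquad\text{and}\qquad\cQ[\alpha+\beta]\cong(\cQ[\alpha])[\beta].
\end{equation}
For the first isomorphism, reverse the orientation of the $\alpha$-edges. For the second, view the clusters of blocks joined by $\alpha$-edges as the new blocks.

\subsection{Sliding edges}
Let $(T,\fm,s,r,w)$ be an edge system. Take Borel maps $s',r':T\to X$ with $(s'(e),s(e))\in\cQ$ and $(r'(e),r(e))\in\cQ$. Put
\begin{equation}\label{eq:slide}
\fm'=\delta_\mu(s',s)\,\fm,\qquad w'=w+\log\delta_\mu(r',r)-\log\delta_\mu(s',s).
\end{equation}
This is again an edge system, since $(s',r',w')$ and $(s,r,w)$ determine each other up to countably many choices. We call it a \emph{slide} of the first one, and write $M\approx M'$ for the two profiles. Slides can be composed and inverted, so $\approx$ is an equivalence relation. It is compatible with countable sums.

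\begin{lemma}\label{lem:calculus}
The following assertions hold.
\begin{itemize}
\item[(i)] If $M\approx M'$, then $\cQ[M]\cong\cQ[M']$.
\item[(ii)] If $M\approx M+N$, then $M\approx M+\infty\cdot N$.
\item[(iii)] Assume that $\cQ_\mu$ is ergodic. Let $M$ be finite, with $M\ll[\theta]$ for some finite measure $\theta$. Then $M\approx[\alpha]$, where $\alpha$ is the marginal of $M$ on $\R$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On a subset of $T$ where $s'=\varphi\circ s$ with $\varphi\in[\cQ]$, we have
\[
\fm'=\int\delta_\mu(\varphi x,x)\,\fm^+_x\,\rd\mu(x)=\int\fm^+_{\varphi^{-1}y}\,\rd\mu(y).
\]
Hence the total intensity $\sum_{v\in[x]}\fm_v^+$ of a block is the same for both systems. Since $e^{w'}\fm'=\delta_\mu(r',r)e^w\fm$, the same holds for incoming edges. So both constructions produce the same random tree of blocks with the same labels. Only the endpoints of the edges inside the blocks differ. Moving these endpoints is the required isomorphism.

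(ii) Let $\Phi:T_M\sqcup T_N\to T_M$ be a bijection realizing the slide. The sets $\Phi^k(T_N)$, $k\geq1$, are disjoint subsets of $T_M$, and each is a slide of $T_N$. Thus $M\approx M_1+\infty\cdot N$ for some $M_1$. The right hand side is unchanged when $\infty\cdot N$ is added.

(iii) Let $K\subset[\cQ_\mu]$ be a countable ergodic group. Enumerate $K\times K$ as $(\varphi_j)_{j\geq1}$, acting on the two $X$-coordinates. Let $f_0$ and $f_0'$ be the densities of $M$ and $[\alpha]$ with respect to $[\theta]$. Define inductively
\[
g_j=\min(f_{j-1},f'_{j-1}\circ\varphi_j),\qquad f_j=f_{j-1}-g_j,\qquad f_j'=f'_{j-1}-g_j\circ\varphi_j^{-1}.
\]
The limits $f,f'$ have the same marginal on $\R$, and $\min(f,f'\circ\varphi_j)=0$ for all $j$. Since $K\times K$ is ergodic on $X\times X$, for a.e.\ $w$ one of the functions $f(\cdot,\cdot,w)$ and $f'(\cdot,\cdot,w)$ vanishes. Hence both vanish. Sliding the piece $g_j[\theta]$ by $\varphi_j$, for every $j$, carries $M$ to $[\alpha]$.
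\end{proof}

\subsection{The relations \texorpdfstring{$\cR(m)$}{R(m)}}
Let $\cQ_0$ be the orbit relation of a free ergodic pmp action $\Z\curvearrowright(X_0,\mu_0)$. For an s-finite balanced measure $m$, put
\[
\cR(m)=\cQ_0[m/2].
\]
The expected number of steps at the root with increment in $B$ is $m(B)$. The value of $\log\delta_\bP$ between two vertices is the sum of the increments along the geodesic joining their blocks. By \eqref{eq:moves},
\begin{equation}\label{eq:sym}
\cQ_0[\alpha]\cong\cR(\alpha+\alpha^*).
\end{equation}
Moving the root inside its block gives an action of $\Z$ which is the product of $\Z\curvearrowright X_0$ with a Bernoulli shift. So the kernel of $\cR(m)$ is ergodic.

\begin{lemma}\label{lem:corner}
Let $m$ be finite and balanced, and let $U$ be a set of networks of measure $a>0$. Then $\cR(m)|_U\cong\cR(m/a)$.
\end{lemma}

\begin{proof}
The kernel is ergodic, so we may assume that $U$ is the event that the root lies in a subset $U_0\subset X_0$ of measure $a$. Let $\mu_1$ be the normalized restriction of $\mu_0$ to $U_0$. By Lemma \ref{lem:calculus}, we may replace the profile by $\mu_1\otimes\mu_1\otimes m/2$. All edges now have their endpoints in $U_0$, and the intensity at each such vertex is multiplied by $1/a$. The restriction to $U$ is therefore $(\cQ_0|_{U_0})[m/2a]$. Finally, $\cQ_0|_{U_0}\cong\cQ_0$ by Dye's theorem.
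\end{proof}

\begin{proposition}\label{prop:model}
The orbit relation of the action \eqref{eq:bernoulli}, with the measure $\mu$, is isomorphic in a measure preserving way to $\cR(m)$, where $m$ is its weight measure.
\end{proposition}

\begin{proof}
We show that both relations come from the following recipe. The data are:
\begin{itemize}
\item a free ergodic pmp action $\Z\curvearrowright Z$, whose orbits serve as blocks;
\item finitely many spaces of \emph{ports} $P_j^+,P_j^-$, with finite-to-one maps to $Z$, each with the finite measure obtained by integrating the counting measure;
\item for each $j$, two laws $\nu^{(j)},\eta^{(j)}$ for the labels.
\end{itemize}
Start from the block of a random point of $Z$. Join each unused port in $P_j^+$ to a port of a new block, this new port being drawn from the normalized measure on $P_j^-$. Give the edge an independent label of law $\nu^{(j)}$. Treat unused ports in $P_j^-$ symmetrically, with label law $\eta^{(j)}$, and iterate.

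The resulting change of root relation depends only on the label laws and on the masses of the $P_j^\pm$. Indeed, lying over the same orbit is an ergodic hyperfinite measure preserving relation on $Z\sqcup\bigsqcup_{j,\pm}P_j^\pm$. For two sets of data with the same masses, Dye's theorem gives an isomorphism that respects this partition. Apply it in every block of the network. This gives a bijection which preserves the recipe, hence the law, and commutes with change of root.

Now choose $i_0$ with $\nu_{i_0}\neq\eta_{i_0}$ and split $Y_{i_0}$ into two cells of positive measure. For $i\neq i_0$, regard $Y_i$ as a single cell. Let $j$ run over the pairs $(i,C)$, where $C$ is a cell of $Y_i$.

For the Bernoulli action, take the cosets of $\langle a_1\rangle$ as blocks. Let $Z$ record, at each vertex of the root block, the cells containing the labels of the outgoing and incoming $a_{i_0}$-edges. Then $\Z\curvearrowright Z$ is a nontrivial Bernoulli shift. The ports of type $(i,C)$ are the ends of the $a_i$-edges with label in $C$. By Section \ref{sec:labels}, the labelled tree follows the recipe, with masses $\nu_i(C),\eta_i(C)$ and label laws $\nu_i(\cdot\mid C),\eta_i(\cdot\mid C)$.

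On the Poisson side, consider the edge system
\[
T=\bigsqcup_{(i,C)}X_0\times X_0\times C\times[0,1]^2,\qquad\fm=\mu_0\otimes\mu_0\otimes\nu_i\otimes\Leb,\qquad w=\log\frac{\rd\eta_i}{\rd\nu_i}.
\]
By \eqref{eq:sym}, it produces $\cR(m)$. Attach the first $[0,1]$-coordinate of each edge to its source and the second to its target. Let $Z$ record the root in $X_0$, together with the finite Poisson subsets of $[0,1]$ attached in this way to the vertices of its block. Then $Z$ is the product of $X_0$ with a Bernoulli shift. The ports are the points of these finite sets. By Mecke's formula and the identity $e^w\nu_i=\eta_i$, the network follows the recipe with the same masses and label laws as before.
\end{proof}

\section{Absorption of edges}

The isomorphisms in Theorem \ref{thm:main} come from the following result. Its proof rests on one observation: sliding either end of an edge can produce the same new weight, but the two operations produce different amounts of edges.

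\begin{theorem}\label{thm:absorb}
Let $m$ be a finite balanced measure that is not concentrated at $0$. Then $\cR(m)\cong\cR(\overline m)$.
\end{theorem}

\begin{proof}
Put $\cQ=\cQ_0[m/4]$ and denote its probability space by $(X,\mu)$. Its kernel is ergodic, and $\cR(m)\cong\cQ[m/4]$ by \eqref{eq:moves}. All slides below are over $\cQ$.

Put $\rho=\rho_m/4$. Let $\alpha$ and $\beta$ be its images under $w$ and $w+u$. Then $\alpha\leq m/4$ and $\alpha+\beta\sim m^\flat$. We claim that
\begin{equation}\label{eq:claim}
[\alpha]\approx[\infty\cdot(\alpha+\beta)].
\end{equation}
Granting this, we get $[m/4]\approx[m/4+\infty\cdot m^\flat]$. By Lemma \ref{lem:calculus}(i) and \eqref{eq:moves},
\[
\cR(m)\cong\cQ[m/4+\infty\cdot m^\flat]\cong\cQ_0[m/2+\infty\cdot m^\flat]=\cR(\overline m).
\]

We now prove \eqref{eq:claim}. For $\varphi\in[\cQ]$, put $u_\varphi(y)=\log\delta_\mu(\varphi y,y)$. In the network of $\cQ$, consider the paths made of $k$ consecutive steps leading away from the root. Their total increments have intensity $(m/2)^{*k}$. So, as $\varphi$ runs over a countable group generating $\cQ$, the laws of the $u_\varphi$ jointly dominate $\sigma$.

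We can therefore cut $\rho$ into countably many pieces, according to the value of $u$, on each of which $u$ is bounded, has constant sign, and has a law dominated by that of a single $u_\varphi$. Since $\approx$ is compatible with countable sums, it suffices to treat one such piece. We keep the notation $\rho,\alpha,\beta$ for it.

Disintegrate $\rho$ over the law of $u_\varphi$, with finite fibre measures $\rho^u$. By the definition of $\rho_m$, we have $\rho^u\ll m$ and $\rho^u*\delta_u\ll m*\sigma$ for a.e.\ $u$. On $X\times X\times\R$, consider the finite measure
\[
\rd\mu(x)\,\rd\mu(y)\,\rd\rho^{u_\varphi(y)}(w).
\]

\emph{Sliding the target.} Let $M_1$ be the image of this measure under $(x,y,w)$. Then $M_1\ll[m]$, so $M_1\approx[\alpha]$ by Lemma \ref{lem:calculus}(iii). Slide the target from $y$ to $\varphi y$. By \eqref{eq:slide}, the mass is unchanged and the weight becomes $w+u_\varphi(y)$. The new profile is absolutely continuous with respect to $[m*\sigma]$, and its marginal on $\R$ is $\beta$. Hence
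\[
[\alpha]\approx[\beta].
\]

\emph{Sliding the source.} Let $M_2$ be the image of the same measure under $(\varphi y,x,w)$. Again $M_2\approx[\alpha]$. Slide the source from $\varphi y$ to $y$. The weight again becomes $w+u_\varphi(y)$, but now the mass is multiplied by $e^{-u_\varphi(y)}$. Hence
\[
[\alpha]\approx[\beta'],\qquad\text{where }\beta'=(w+u)_*(e^{-u}\rho).
\]

Since $u$ has constant nonzero sign, one of $\beta,\beta'$ equals the other plus a measure equivalent to $\beta$. As $[\beta]\approx[\beta']$, Lemma \ref{lem:calculus}(ii) gives $[\alpha]\approx[\infty\cdot\beta]$. Summing countably many copies, we also get $[\infty\cdot\alpha]\approx[\infty\cdot\beta]$. Therefore
\[
[\alpha]\approx[\infty\cdot\beta]+[\infty\cdot\beta]\approx[\infty\cdot\alpha]+[\infty\cdot\beta],
\]
which is \eqref{eq:claim}.
\end{proof}

\section{Measures with nonamenable kernel}

In this section, $\Gamma=\F_n\curvearrowright(X,\mu)$ is an action of the form \eqref{eq:bernoulli} and $\cR$ is its orbit relation. We write $x_k=(x_{i,k})_i$ for $k\in\Gamma$. A function is \emph{local} if it depends on finitely many coordinates $x_k$.

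\begin{theorem}\label{thm:unique}
Let $\mu'\sim\mu$ be a probability measure such that $\cR_{\mu'}$ is ergodic and nonamenable. Then there are $g_0\in\Gamma$, $c>0$ and a non-null set $U\subset X$ such that
\[
\mu'(A)=c\,\mu(g_0^{-1}A)\qquad\text{for all measurable } A\subset U.
\]
\end{theorem}

Put $\cS=\cR_{\mu'}$, $h=\log(\rd\mu'/\rd\mu)$ and $A_g=\{x:(g^{-1}x,x)\in\cS\}$. We have
\begin{equation}\label{eq:cob}
h(x)-h(g^{-1}x)=\log\delta_\mu(g^{-1}x,x)\qquad\text{for a.e. } x\in A_g.
\end{equation}
For $t\in\R$, define a unitary representation of $\Gamma$ on $\rL^2(X,\mu)$ and a unit vector by
\[
(\pi_t(g)\xi)(x)=\delta_\mu(g^{-1}x,x)^{1/2+\mathbf it}\,\xi(g^{-1}x),\qquad\zeta_t=e^{(1/2+\mathbf it)h}.
\]
By \eqref{eq:cob}, $\pi_t(g)\zeta_t=\zeta_t$ on $A_g$. For $F\subset\Gamma$, let $\mathrm E_F$ be the conditional expectation onto the coordinates in $F$.

\begin{lemma}\label{lem:tight}
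There is a finite set $F\subset\Gamma$ such that $\inf_t\|\mathrm E_F\zeta_t\|_2>0$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $t_j\in\R$ such that $\xi_j=\zeta_{t_j}$ satisfies $\|\mathrm E_F\xi_j\|_2\to0$ for every finite $F$. We will deduce that $\cS$ is amenable.

\emph{Step 1: an almost equivariant isometry.} Put $p_k=1-\mathrm E_{\Gamma\setminus\{k\}}$. For a finite set $E\subset\Gamma$, put
\[
P_E=\prod_{k\in E}p_k\prod_{k\notin E}(1-p_k).
\]
These projections are orthogonal and sum to $1$. Moreover, $P_E\xi_j\to0$ for each $E$.

Let $b_E$ be the probability measure on $E$ proportional to $1+|k|$, and let $b_\emptyset$ be the point mass at the identity. Write $N(E)=\sum_{k\in E}(1+|k|)$. Balls in $\Gamma$ are finite. So when $E\to\infty$ in the countable set of finite subsets of $\Gamma$, we have $N(E)\to\infty$ and $|E|/N(E)\to0$. If $E'\,\triangle\,gE\subset F$, the unnormalized measures on $E'$ and $gE$ differ in norm by at most $|g||E|+N(F)$. Thus, for fixed $g$ and finite $F$,
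\begin{equation}\label{eq:bE}
\sup_{E'\triangle gE\subset F}\|b_{E'}-g\,b_E\|_1\longrightarrow0\qquad\text{as } E\to\infty.
\end{equation}
Define an isometry $V:\rL^2(X)\to\rL^2(X)\otimes\ell^2(\Gamma)$ by $V\xi=\sum_EP_E\xi\otimes b_E^{1/2}$. Let $\lambda$ be the left regular representation. We claim that, for every bounded local function $a$ and every $g\in\Gamma$,
\begin{equation}\label{eq:V}
\|VT_j\xi_j-(T_j\otimes\lambda_g)V\xi_j\|\longrightarrow0,\qquad\text{where } T_j=a\,\pi_{t_j}(g).
\end{equation}
By \eqref{eq:RN}, there is a finite set $F$, independent of $j$, such that $T_jp_k=p_{gk}T_j$ whenever $gk\notin F$. Define $V'$ and $V''$ like $V$, with $b_E$ replaced by $b_{E\setminus F}$ and $b_{gE\setminus F}$ respectively. Then $V'T_j=(T_j\otimes1)V''$.

By \eqref{eq:bE}, the operators $V-V'$ and $(1\otimes\lambda_g)V-V''$ have orthogonal blocks, indexed by $E$, whose norms tend to $0$. So they send to a null sequence any bounded sequence whose $P_E$-components tend to $0$. This applies to $\xi_j$. It also applies to $T_j\xi_j$, because $P_{E'}T_jP_E=0$ unless $E'\,\triangle\,gE\subset F$. This proves \eqref{eq:V}.

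\emph{Step 2: an equivariant mean.} Fix a nonprincipal ultrafilter $\omega$. For $f\in\ell^\infty(\Gamma)$ with $0\leq f\leq1$, consider the positive functional
\[
a\longmapsto\lim_{j\to\omega}\langle(a\otimes f)V\xi_j,V\xi_j\rangle
\]
on bounded local functions. By \eqref{eq:V} and $|\xi_j|^2=e^h$, it equals $\mu'$ when $f=1$, and so it is dominated by $\mu'$ in general. Let $\Psi(f)$ be its density with respect to $\mu'$. This defines a unital positive linear map $\Psi:\ell^\infty(\Gamma)\to\rL^\infty(X)$.

Let $B\subset A_g$, and let $a$ be a local function with $0\leq a\leq1$ that is close to $1_B$ in measure. The functions $|\zeta_t|$ and $|\pi_t(g)\zeta_t|$ do not depend on $t$. Hence $\|a\pi_t(g)\zeta_t-a\zeta_t\|_2$ is small, uniformly in $t$. Write $(g\cdot f)(k)=f(g^{-1}k)$. By \eqref{eq:V},
\begin{align*}
\int a^2\,\Psi(g\cdot f)\,\rd\mu'&=\lim_{j\to\omega}\langle(1\otimes g\cdot f)Va\xi_j,Va\xi_j\rangle,\\
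\int(a\circ g)^2\,\Psi(f)\,\rd\mu'&=\lim_{j\to\omega}\langle(1\otimes g\cdot f)VT_j\xi_j,VT_j\xi_j\rangle .
\end{align*}
Letting $a\to1_B$, we get $\int_B\Psi(g\cdot f)\,\rd\mu'=\int_{g^{-1}B}\Psi(f)\,\rd\mu'$. Since $g^{-1}$ preserves $\mu'$ on $A_g$, this means that
\begin{equation}\label{eq:Psi}
\Psi(g\cdot f)(x)=\Psi(f)(g^{-1}x)\qquad\text{for a.e. } x\in A_g.
\end{equation}

\emph{Step 3: Reiter's condition.} For $k\in\Gamma$, let $c_N(k)$ be the average of the point masses at the prefixes of $k$ of lengths $\min(l,|k|)$, for $0\leq l<N$. It is supported in the ball of radius $N$. Since $\Gamma$ is free, $\sup_k\|c_N(gk)-g\,c_N(k)\|_1\to0$ for every $g$.

Apply $\Psi$ to the finitely many coordinates of $k\mapsto c_N(k)$. We obtain probability measures $q_N(x)$ on $\Gamma$. By \eqref{eq:Psi} and positivity,
\[
\|q_N(x)-g\,q_N(g^{-1}x)\|_1\longrightarrow0\qquad\text{for a.e. } x\in A_g.
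\]
Push $q_N(x)$ to the orbit of $x$ by $k\mapsto k^{-1}x$. Then push it to $[x]_\cS$ by sending $z$ to the first point $gz$ that lies in $[x]_\cS$, for a fixed enumeration of $\Gamma$. The second map depends only on the class $[x]_\cS$. So the resulting measures satisfy Reiter's condition for $\cS$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Take $F$ as in Lemma \ref{lem:tight}. We may enlarge it to a ball centred at the identity. Let $x,x'$ have law $\mu$, agree on $F$, and be conditionally independent elsewhere. Then
\[
\|\mathrm E_F\zeta_t\|_2^2=\mathbf E\big[e^{(h(x)+h(x'))/2}\,e^{\mathbf it(h(x)-h(x'))}\big].
\]
Averaging over $t\in[-L,L]$ and letting $L\to\infty$ shows that $h(x)=h(x')$ with positive probability. So the conditional law of $h$ given $x|_F$ has an atom with positive probability. Selecting an atom measurably, we find a function $h_0$ of $x|_F$ that coincides with $h$ on a non-null set $U_0$.

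The relation $\cS$ is ergodic and nonamenable, so $\cS|_{U_0}$ has infinite classes. We can therefore choose $g$ with $gF\cap F=\emptyset$ such that $U_1=U_0\cap gU_0\cap A_g$ is non-null. On the geodesic from the identity to $g$, the edges whose head lies in $F$ form an initial segment. Let $g_0$ be its endpoint. By \eqref{eq:cob}, for a.e.\ $x\in U_1$,
\[
h_0(x)-\log\delta_\mu(g_0^{-1}x,x)=h_0(g^{-1}x)+\log\delta_\mu(g^{-1}x,g_0^{-1}x).
\]
By \eqref{eq:RN}, the left hand side depends only on the coordinates in $F$, and the right hand side only on those outside $F$. Two independent random variables can agree with positive probability only at common atoms. Hence the left hand side equals a constant $\log c$ on a non-null set $U\subset U_1$. On $U$ we have $e^{h(x)}=c\,\delta_\mu(g_0^{-1}x,x)$, as required.
\end{proof}

\section{The classification theorem}

It remains to recover $\overline m$ from the relation $\cR(m)$ together with its measure.

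\begin{lemma}\label{lem:ac}
Let $m$ be s-finite and balanced. On some event, choose measurably $k$ steps along distinct edges of the network of $\cR(m)$. Then the joint law of their increments is absolutely continuous with respect to $m^{\otimes k}$.
\end{lemma}

\begin{proof}
Write $m/2=\sum_j\alpha_j$ with all $\alpha_j$ and $\alpha_j^*$ finite. Realize the edge labels as $(s,r,j,w,t)$, with $t$ uniform in $[0,1]$. Erase the coordinates $w$. What remains determines an enumeration of the edges. Conditionally on it, the erased weights are independent, with laws dominated by $m$. The assertion follows for each fixed choice of indices and directions, and there are only countably many such choices.
\end{proof}

\begin{theorem}\label{thm:invariant}
Let $m,m'$ be finite balanced measures that are not concentrated at $0$. If $\cR(m)\cong\cR(m')$, then $\overline m=\overline{m'}$.
\end{theorem}

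\begin{proof}
By Lemma \ref{lem:ac}, $\Lambda(m)$ is the set of values that $\log\delta_\bP$ takes on non-null subsets of $\cR(m)$. So $\Lambda(m)=\Lambda(m')$, and we call this group $\Lambda$.

We first compare the two measures on $\Lambda$. If $\Lambda\neq0$, both give infinite mass to each of its points, by Lemma \ref{lem:sat}(ii). Suppose that $\Lambda=0$. By Lemma \ref{lem:ac}, a geodesic containing a step with nonzero increment almost surely has nonzero total increment. So the kernel of $\cR(m)$ is generated by the $\Z$-action on the blocks and the edges of weight $0$. This graph is acyclic, so the kernel has cost $1+m(\{0\})/2$. Hence $m(\{0\})=m'(\{0\})$, and Lemma \ref{lem:sat}(iii) applies.

By symmetry, it now suffices to prove that
\begin{equation}\label{eq:goal}
\overline{m'}(B)\leq m(B)\qquad\text{for every Borel set } B\subset\R\setminus\Lambda\text{ with } m^\flat(B)=0.
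\end{equation}
By Theorem \ref{thm:absorb}, $\cR(m)\cong\cR(\overline{m'})$. We identify these two relations. Each class then carries two networks, with the same modulus. We call the one coming from $\cR(m)$ \emph{red} and the one coming from $\cR(\overline{m'})$ \emph{blue}.

Choose measurably a blue step $e'$ from the root $x$ to a vertex $y$, with increment $w'\in B$. Note that $B$ contains no atom of $m$ or of $\overline{m'}$. Deleting $e'$ cuts the class into two sides. Follow the red geodesic from $x$ to $y$. It alternates between moves inside red blocks and red steps. At some point it passes from the side of $x$ to the side of $y$. The blue geodesic between the two vertices involved contains $e'$.

This passage is almost surely not a move inside a red block. Otherwise $w'$ and the increments of some other blue edges would sum to $0$, which has probability zero by Lemma \ref{lem:ac}. So the passage is a red step $e$. Let $w$ be its increment and put $u=w'-w$. There are two expressions for $u$:
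\begin{itemize}
\item $u$ is the sum of the increments of the other steps on the red geodesic from $x$ to $y$;
\item $-u$ is the sum of the increments of the steps other than $e'$ on the blue geodesic between the ends of $e$.
\end{itemize}

Consider first the event $\{u\neq0\}$. By the first expression and Lemma \ref{lem:ac}, the law of $(w,u)$ on this event is dominated by $m\otimes\sigma$. By the second expression and the same lemma, the law of $(w+u,u)=(w',u)$ is dominated by a product measure. Lemma \ref{lem:sat}(i) shows that the law of $w'$ on this event is dominated by $m^\flat$. Since $m^\flat(B)=0$, the event is null. Thus $w=w'\in B$ almost surely.

If $\Lambda\neq0$, then $m(B)=0$ by Lemma \ref{lem:sat}(ii). So almost surely no such step $e'$ exists, and $\overline{m'}(B)=0$.

If $\Lambda=0$, then $u=0$ forces all the other increments on the red geodesic to vanish. So the initial vertex of $e$ is equivalent to $x$ under the kernel. By Lemma \ref{lem:ac}, steps of the same colour with increments in $B$ have pairwise distinct increments. Hence $e'\mapsto e$ is a well defined injection, independent of the root, from the blue steps with increment in $B$ to the red steps with increment in $B$. It moves initial vertices within classes of the kernel, which is measure preserving. Comparing the expected numbers of such steps at the root gives $\overline{m'}(B)\leq m(B)$. This proves \eqref{eq:goal}.
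\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cR,\cR'$ be the two orbit relations, with product measures $\mu,\mu'$. By Proposition \ref{prop:model}, $\cR\cong\cR(m)$ and $\cR'\cong\cR(m')$.

$\mathrm{(iii)}\Rightarrow\mathrm{(i)}$. By symmetry, assume $t\geq1$. Choose $U\subset X$ with $\mu(U)=1/t$. By Theorem \ref{thm:absorb} and Lemma \ref{lem:corner},
\[
\cR'\cong\cR(\overline{m'})=\cR(\overline{tm})\cong\cR(tm)\cong\cR|_U .
\]
Since $\cR$ is of type III, it is isomorphic to $\cR|_U$ as a nonsingular relation.

$\mathrm{(i)}\Rightarrow\mathrm{(ii)}$. The crossed product of a free action depends only on its orbit relation \cite{FM77}.

For the remaining implications, assume that $m'$ has an atom. Then $\overline{m'}(\{0\})>0$ by Lemma \ref{lem:sat}. In $\cR(\overline{m'})$, the blocks and the edges of weight $0$ generate a subrelation of the kernel of cost greater than $1$. So $\cR'_{\mu'}$ is nonamenable. It is also ergodic.

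$\mathrm{(ii)}\Rightarrow\mathrm{(i)}$. The second action is nonamenable, so its crossed product has a unique Cartan subalgebra. An isomorphism of the factors can thus be corrected to carry $\rL^\infty(X)$ onto $\rL^\infty(X')$. It then yields an orbit equivalence \cite{FM77}.

$\mathrm{(i)}\Rightarrow\mathrm{(iii)}$. Use the orbit equivalence to view $\mu'$ as a measure on $X$. By Theorem \ref{thm:unique}, there are non-null sets $U\subset X$ and $U'\subset X'$ with $\cR|_U\cong\cR'|_{U'}$. Put $a=\mu(U)$ and $a'=\mu'(U')$. Lemma \ref{lem:corner} gives $\cR(m/a)\cong\cR(m'/a')$. By Theorem \ref{thm:invariant}, $\overline m/a=\overline{m'}/a'$.
\end{proof}

\section{Explicit computations of the invariant}

\begin{proposition}\label{prop:compute}
Let $m$ be a weight measure, with nonatomic part $m_c$, and put $\Lambda=\Lambda(m)$.
\begin{itemize}
\item[(i)] Assume that $m_c$ is thin or zero. If $\Lambda=0$, then $\overline m=m$. If $\Lambda\neq0$, then $\overline m=\infty\cdot\sum_{\lambda\in\Lambda}m*\delta_\lambda$.
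\item[(ii)] If $\Lambda=0$ and $m_c$ is absolutely continuous, then $\overline m=m(\{0\})\delta_0+\infty\cdot\Leb$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\sigma_c$ be the nonatomic part of $\sigma$. By Lemma \ref{lem:sat} and its proof, it suffices to show that $\rho_m$ is singular to $m\otimes\sigma_c$.

The atoms of $m$ contribute nothing, since their images lie on countably many lines parallel to the diagonal. Suppose that $m_c$ contributes. Put $\theta=m*\sigma$. Then there is a nonzero function $f\geq0$ on $(\R^2,\theta\otimes\sigma_c)$ with $f(\cdot,u)\theta\leq m_c*\delta_u$ for a.e.\ $u$. We have
\[
\iiint f(v,u)f(v,u')\,\rd\theta(v)\,\rd\sigma_c(u)\,\rd\sigma_c(u')=\int\Big(\int f(v,u)\,\rd\sigma_c(u)\Big)^2\rd\theta(v)>0 .
\]
So $m_c*\delta_u$ and $m_c*\delta_{u'}$ fail to be mutually singular for a non-null set of pairs $(u,u')$. By thinness, $u-u'$ then lies in a fixed countable set. This is impossible, as $\sigma_c$ is nonatomic.

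(ii) The class of $m_c$ is symmetric and nonzero. So $m_c*m_c$ has a positive density near $0$, and $\sigma\sim\Leb$. It follows that $\rho_m=m_c\otimes\sigma$ and $m^\flat\sim\Leb$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ap}]
Here $m$ is atomic and $\Lambda(m)\neq0$. By Proposition \ref{prop:compute}(i), $\overline m$ is infinity times the counting measure on $\Lambda(m)$. So $\Lambda(m)$ is a complete invariant.

Adding an unlabelled generator does not change $\Lambda(m)$, and hence does not change the orbit relation up to isomorphism. After doing so, two of the generators act as a pmp Bernoulli action of $\F_2$. That action has spectral gap, so the relation is strongly ergodic. Its kernel is ergodic, so by \cite[Section 5]{HMV17} its Sd invariant is the range $\exp\Lambda(m)$ of $\delta_\mu$. It is of type $\III_\lambda$ exactly when this group is $\lambda^\Z$.
\end{proof}

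\begin{proof}[Proof of Corollary \ref{cor:cont}]
(i) The measures $2(n-2)\delta_0+\infty\cdot\Leb$, for $n\geq3$, are proportional to one another.

(ii) We have $\overline m=m$ and $\overline{m'}=m'$. Both $m_c$ and $m'_c$ have mass $2$. So $m'=tm$ forces $t=1$, and then $n=n'$ and $m_c=m_c'$. The converse is immediate from Theorem \ref{thm:main}.
\end{proof}

\begin{example}
If $\nu_n$ and $\eta_n$ are Gaussian measures on $\R$ with the same variance and different means, then Corollary \ref{cor:cont}(i) applies. The orbit relation depends neither on the means nor on $n\geq3$.

Now let $\nu_n=\kappa$ be the Cantor measure on the middle third set $C$, and let $\rd\eta_n/\rd\nu_n$ be proportional to $y\mapsto e^y$. The reflection of $\kappa$ is one of its translates, so $m_c$ is equivalent to a sum of two translates of $\kappa$.

A real number $s$ has at most two ternary expansions with digits in $\{-2,0,2\}$. If $y$ and $y-s$ both lie in $C$, the differences of their digits form such an expansion, and each nonzero digit of it determines the corresponding digit of $y$. Hence $\kappa(C\cap(C+s))=0$ unless $s$ has such an expansion with finitely many nonzero digits. So $m_c$ is thin. For these marginals, the type $\III_1$ factors $\rL^\infty(X)\rtimes\F_n$, $n\geq3$, are pairwise nonisomorphic.
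\end{example}

\begin{thebibliography}{GPTTW26}

\bibitem[Bo11]{Bo11} L. Bowen, \emph{Orbit equivalence, coinduced actions and free products}, and \emph{Stable orbit equivalence of Bernoulli shifts over free groups}. Groups Geom. Dyn. \textbf{5} (2011), 1--15 and 17--38.

\bibitem[Co74]{Co74} A. Connes, \emph{Almost periodic states and factors of type $\III_1$}. J. Funct. Anal. \textbf{16} (1974), 415--445.

\bibitem[CFW81]{CFW81} A. Connes, J. Feldman, B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}. Ergodic Theory Dynam. Systems \textbf{1} (1981), 431--450.

\bibitem[Dy59]{Dy59} H. A. Dye, \emph{On groups of measure preserving transformations. I}. Amer. J. Math. \textbf{81} (1959), 119--159.

\bibitem[FM77]{FM77} J. Feldman, C. C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. I, II}. Trans. Amer. Math. Soc. \textbf{234} (1977), 289--359.

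\bibitem[Ga00]{Ga00} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}. Invent. Math. \textbf{139} (2000), 41--98.

\bibitem[GPTTW26]{GPTTW26} D. Gaboriau, A. Poulin, A. Tserunyan, R. Tucker-Drob, K. Wr\'obel, \emph{The measure equivalence classification of Baumslag--Solitar groups}. arXiv:2610.34323.

\bibitem[HMV17]{HMV17} C. Houdayer, A. Marrakchi, P. Verraedt, \emph{Strongly ergodic equivalence relations: spectral gap and type III invariants}. Ergodic Theory Dynam. Systems \textbf{39} (2019), 1904--1935.

\bibitem[HSV16]{HSV16} C. Houdayer, D. Shlyakhtenko, S. Vaes, \emph{Classification of a family of non almost periodic free Araki--Woods factors}. J. Eur. Math. Soc. \textbf{21} (2019), 3113--3142.

\bibitem[HV13]{HV13} C. Houdayer, S. Vaes, \emph{Type III factors with unique Cartan decomposition}. J. Math. Pures Appl. \textbf{100} (2013), 564--590.

\bibitem[Ka97]{Ka97} V. A. Kaimanovich, \emph{Amenability, hyperfiniteness, and isoperimetric inequalities}. C. R. Acad. Sci. Paris \textbf{325} (1997), 999--1004.

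\bibitem[Kr76]{Kr76} W. Krieger, \emph{On ergodic flows and the isomorphism of factors}. Math. Ann. \textbf{223} (1976), 19--70.

\bibitem[LP17]{LP17} G. Last, M. Penrose, \emph{Lectures on the Poisson process}. Cambridge University Press, 2017.

\bibitem[Oz06]{Oz06} N. Ozawa, \emph{A Kurosh-type theorem for type $\mathrm{II}_1$ factors}. Int. Math. Res. Not. (2006), Art. ID 97560.

\bibitem[Po24]{Po24} A. Poulin, \emph{Elasticity of free type III actions of free groups}. arXiv:2412.07047.

\bibitem[Sh97]{Sh97} D. Shlyakhtenko, \emph{Free quasi-free states}. Pacific J. Math. \textbf{177} (1997), 329--368.

\bibitem[Th96]{Th96} H. Thorisson, \emph{Transforming random elements and shifting random fields}. Ann. Probab. \textbf{24} (1996), 2057--2064.

\bibitem[VV22]{VV22} S. Vaes, B. Verjans, \emph{Classification results for nonsingular Bernoulli crossed products}. arXiv:2202.07323.

\bibitem[VW17]{VW17} S. Vaes, J. Wahl, \emph{Bernoulli actions of type $\III_1$ and $L^2$-cohomology}. Geom. Funct. Anal. \textbf{28} (2018), 518--562.

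\end{thebibliography}

\end{document}
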